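# Divergence of the correlation length and uniqueness for FK percolation with $1\le q\le4$ on every doubly periodic planar graph

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider FK percolation with $1\le q\le4$ on an arbitrary doubly periodic planar graph with arbitrary periodic couplings. We prove that the correlation length diverges in every direction at the critical point, that the critical susceptibility is infinite, and that the free and wired measures coincide. No integrability, self-duality or further symmetry is assumed. The proof rests on new correlation inequalities for loop models with loop weight $0<n\le2$, which we derive from the theory of Lorentzian polynomials.

## 1. Introduction

### Setting

Let $\mathbb G=(V,E)$ be a connected plane graph with polygonal edges, such that every bounded set meets finitely many edges. Assume that $\mathbb G$ and the couplings $J:E\to(0,\infty)$ are invariant under a lattice of translations of rank two. After an affine change of coordinates, this lattice is $\mathbb Z^2$ and $0\in V$.

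Let $q,\beta>0$ and let $F\subset E$ be finite. Under the measure $\phi_{F,\beta}$ on $\{0,1\}^E$, all edges outside $F$ are closed, and a configuration has weight
$$q^{k(\omega)}\prod_{e\in F}(e^{\beta J_e}-1)^{\omega_e}.$$
Here $k(\omega)$ counts the clusters in the graph spanned by $F$. The usual edge parameter is $p_e=1-e^{-\beta J_e}$. For $q\ge1$, we write $\phi^0_\beta$ and $\phi^1_\beta$ for the free and wired infinite-volume measures, and $\beta_c\in(0,\infty)$ for the percolation threshold.

For $x,y\in V$ and $z\in\mathbb Z^2\setminus\{0\}$, put
$$\tau_\beta(x,y)=\sup_F\phi_{F,\beta}(x\leftrightarrow y),\qquad \frac1{\xi_z(\beta)}=\inf_{k\ge1}\frac{-\log\tau_\beta(0,kz)}{k|z|},\qquad \xi(\beta)=\sup_z\xi_z(\beta).$$
When $q\ge1$, we have $\tau_\beta(x,y)=\phi^0_\beta(x\leftrightarrow y)$, so $\xi_z$ is the usual correlation length in direction $z$.

### Previous results

**The square lattice.** Duminil-Copin [8] proved that $\xi_{(1,0)}$ diverges at the critical point for $1\le q\le4$, and that the critical susceptibility is infinite for $1\le q\le3$. Duminil-Copin, Sidoravicius and Tassion [12] proved that the transition is continuous for $1\le q\le4$, and Glazman and Lammers [14] gave a second proof. The transition is discontinuous for $q>4$ [9]. Recent preprints compute the correlation-length exponent for $q=4$ [6] and for $1<q<4$ [19], the latter using the conformal invariance result of [18].

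**Isoradial graphs.** Duminil-Copin, Li and Manolescu [10] extended continuity to doubly periodic isoradial graphs with their integrable weights. Hansen and Manolescu [17] proved universality of the large-scale geometry within the same class.

**Other periodic planar graphs.** The cases $q=1$ and $q=2$ can be treated by methods special to percolation and the Ising model; see for example [1, 7, 20]. For all $q\ge1$ the transition is sharp [11]. For graphs with the symmetries of the square, Duminil-Copin and Tassion [13] proved a dichotomy between continuous and discontinuous critical behaviour, without deciding which occurs. To my knowledge, divergence of the correlation length was open outside the integrable setting, even for $q=3$ or $q=4$ on the kagome lattice.

### New results

**Theorem 1.** *Let $(\mathbb G,J)$ be as above and let $1\le q\le4$. There is $c>0$ such that the following hold.*

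*(a) For every $z\in\mathbb Z^2\setminus\{0\}$, $\xi_z(\beta)\to\infty$ as $\beta\uparrow\beta_c$. Moreover, $\xi(\beta)\ge c(\beta_c-\beta)^{-1/2}$ for $\beta<\beta_c$ close to $\beta_c$.*

*(b) For all $R\ge2$, $\ \sum_{|x|\le R}\phi^0_{\beta_c}(0\leftrightarrow x)\ge c\log R$.*

*(c) $\phi^0_\beta=\phi^1_\beta$ for every $\beta>0$, including $\beta_c$.*

Part (c) says that there is no latent heat. In particular, the ferromagnetic three- and four-state Potts models have no latent heat on any doubly periodic planar graph. The bound $q\le4$ is optimal, since all three conclusions fail on $\mathbb Z^2$ for $q>4$ [9].

Theorem 1 also decides the dichotomy of [13] for $q\le4$.

**Corollary 2.** *Suppose in addition that $J$ is constant and that $\mathbb G$ is invariant under rotation by $\pi/2$ and reflection in the axes. At $\beta_c$ there is no infinite cluster. Moreover, the probability of crossing $[-R,R]^2$ is bounded away from $0$ and $1$, uniformly in $R\ge1$ and in the boundary condition on $[-2R,2R]^2$.*

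*Proof.* By [13, §§1.3–1.4], either these conclusions hold or $\phi^0_{\beta_c}\ne\phi^1_{\beta_c}$. Theorem 1(c) excludes the second alternative. ∎

I do not prove the absence of an infinite critical cluster without these symmetries. The exponent $1/2$ in (a) is not claimed to be sharp, and on $\mathbb Z^2$ it is weaker than [6, 19].

The quantitative part of the argument does not use the FKG inequality, so it also covers $q<1$.

**Theorem 3.** *Let $0<q\le4$. The set $\{\beta>0:\xi(\beta)<\infty\}$ is open. If $\xi(\beta_0)=\infty$, then for some $c>0$,*
$$\xi(\beta)\ge c|\beta-\beta_0|^{-1/2}\ \text{ for $\beta$ near $\beta_0$},\qquad \sum_{|x|\le R}\tau_{\beta_0}(0,x)\ge c\log R\ \text{ for }R\ge2.$$

### The loop inequalities

Take any finite 4-regular multigraph. Call its vertices *nodes* and its edges *links*. Label the four half-links at each node $v$ by $v_1,\dots,v_4$. In state $\omega_v=1$, two *arcs* join $v_1$ to $v_2$ and $v_3$ to $v_4$. In state $\omega_v=0$, they join $v_2$ to $v_3$ and $v_4$ to $v_1$.

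The arcs and links form $\ell(\omega)$ loops. Given weights $w_v\ge0$, let
$$P(\omega)\propto n^{\ell(\omega)}\prod_vw_v^{\omega_v}.$$
For nodes or links $a,b$, write $a\sim b$ if some loop passes through both.

**Theorem 4.** *Let $0<n\le2$. There is a constant $K$, depending only on $n$, with the following property. Let $a,b$ be links, let $u\ne v$ be nodes of positive weight, and put $P_i=P(\,\cdot\mid\omega_v=i)$. Then*
$$\Big|\sqrt{P_1(a\sim b)}-\sqrt{P_0(a\sim b)}\Big|\le K\sqrt{P_0(a\sim v)\,P_1(b\sim v)},\tag{1}$$
$$|\mathrm{Cov}(\mathbf 1_{a\sim b},\omega_v)|\le K\sqrt{P(a\sim b)\,P(a\sim v)\,P(b\sim v)},\tag{2}$$
$$|\mathrm{Cov}(\omega_u,\omega_v)|\le K\,P(u\sim v).\tag{3}$$

The hypothesis $q\le4$ enters our proofs only through this theorem, with $n=\sqrt q$.

### Standard facts

We use finite energy and the Burton–Keane theorem [5]. For $q\ge1$ we also use the following facts. Their proofs in [16, Chapters 3, 4, 6] apply to periodic weighted graphs.

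- The FKG inequality holds, also after conditioning on finitely many edges.
- The measures $\phi_{F,\beta}$ increase with $F$ and with $\beta$, and they converge to $\phi^0_\beta$ as $F\uparrow E$.
- The measures $\phi^0_\beta$ and $\phi^1_\beta$ are periodic and mixing. They are equal if their one-edge marginals are equal.
- For $\beta<\beta'$, we have $\phi^0_\beta\le\phi^1_\beta\le\phi^0_{\beta'}$ in the stochastic order.
- The dual of $\phi^1_\beta$ is the free measure on the dual graph $\mathbb G^*$ with the dual weights.

## 2. A four-point inequality for determinants

Fix $0<n\le2$. Put $\|0\|=0$, and for rational $t\ne0$ put
$$\|t\|=\begin{cases}|t|^s,\quad s=\log_2(2n)\in(0,2],&\text{if }n>1/2,\\ (2n)^{\operatorname{ord}_2t},&\text{if }n\le1/2,\end{cases}$$
where $\operatorname{ord}_2$ is the 2-adic valuation. This function is multiplicative. It satisfies $\|\pm1\|=1$, $\|2\|=2n$, and $\|k\|\le k^2$ for integers $k$. Also,
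$$\sum_{i,j}c_ic_j\|t_i-t_j\|\le0\qquad\text{whenever }c_i\in\mathbb R\text{ and }\sum_ic_i=0.\tag{4}$$

For $s<2$, (4) follows from $|t|^s=C_s\int_0^\infty(1-\cos rt)\,r^{-1-s}\,dr$, and the case $s=2$ is a limit. In the 2-adic case, $\|t-t'\|\le r$ is an equivalence relation for each $r>0$, so its indicator is a positive semidefinite kernel. Then (4) follows from $\|t\|=\int_0^\infty(1-\mathbf 1_{\|t\|\le r})\,dr$.

We need two results of Brändén and Huh [4, Theorem 2.25 and Corollary 2.11]. The zero polynomial counts as Lorentzian.

- **(L1)** Let $f$ be a multi-affine homogeneous polynomial of degree $d\ge2$ with nonnegative coefficients. Suppose that its support is the set of bases of a matroid, and that each partial derivative of order $d-2$ has a Hessian with at most one positive eigenvalue. Then $f$ is Lorentzian.
- **(L2)** Derivatives in nonnegative directions preserve the Lorentzian property. The Hessian of a Lorentzian quadratic has at most one positive eigenvalue.

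In the next lemma, a *measure* is a finitely supported nonnegative measure on $\mathbb Q^d$.

**Lemma 5.** *Fix measures $m_3,\dots,m_d$. For two further measures, put*
$$Q(m_1,m_2)=\sum_{y_1,\dots,y_d}\|\det(y_1,\dots,y_d)\|\prod_{i=1}^dm_i(y_i).$$
*For any measures $\sigma_1,\dots,\sigma_4$, the numbers $Q_{ij}=Q(\sigma_i,\sigma_j)$ satisfy*
$$\Big|\sqrt{Q_{13}Q_{24}}-\sqrt{Q_{14}Q_{23}}\Big|\le\sqrt{Q_{12}Q_{34}}.$$

The ingredients are known. Powers of determinants and valuated matroids give Lorentzian polynomials [2, 4], and triangle inequalities of this kind are studied in [3]. We include the derivation.

*Proof.* Let $Y\subset\mathbb Q^d$ be a finite spanning set containing all the supports. Define
$$f(X)=\sum_{S\subset Y,\ |S|=d}\|\det S\|\prod_{y\in S}X_y.$$
Its support is the set of bases of a linear matroid.

If $|S|=d-2$, the Hessian of $\partial^Sf$ has entries $\|\det(S,y,y')\|$. It vanishes when $S$ is dependent. Otherwise, choose coordinates on $\mathbb Q^d/\operatorname{span}S$ in which each $y\in Y$ has the form $\lambda_y(1,t_y)$, possibly with $\lambda_y=0$. The entries are then a positive constant times
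$$\|\lambda_y\|\,\|\lambda_{y'}\|\,\|t_y-t_{y'}\|.$$
By (4), this matrix has at most one positive eigenvalue. Hence $f$ is Lorentzian by (L1).

Write $\partial_m=\sum_ym(y)\,\partial/\partial X_y$. Then $Q(m_1,m_2)=\partial_{m_1}\cdots\partial_{m_d}f$. By (L2), the $4\times4$ matrix $(Q_{ij})$ has at most one positive eigenvalue. This remains true when its nonnegative diagonal is replaced by zeros.

The resulting matrix has trace zero, so it is either zero or has exactly one positive eigenvalue. Its determinant is therefore at most $0$. With $A=\sqrt{Q_{12}Q_{34}}$, $B=\sqrt{Q_{13}Q_{24}}$ and $C=\sqrt{Q_{14}Q_{23}}$, this determinant equals
$$-(A+B+C)(-A+B+C)(A-B+C)(A+B-C).$$
It would be positive if one of $A,B,C$ exceeded the sum of the other two. ∎

## 3. Proof of Theorem 4

### Loop weights as determinants

We use random signs, in the spirit of Godsil and Gutman [15]. Identify the half-links with the standard basis of $\mathbb Q^d$, where $d$ is four times the number of nodes. Given $\omega$, form a $d\times d$ matrix with the following rows.

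- For each node $v$, the row $r_v=v_1+v_2+v_3+v_4$.
- For each node $v$, the *state row* $s_v^{\omega_v}$, where $s_v^1=v_1+v_2$ and $s_v^0=v_2+v_3$.
- For each link $a$ with halves $a',a''$, the row $t_a=a'+\varepsilon_aa''$.

The $\varepsilon_a$ are independent uniform signs, and $\mathbb E$ denotes their average.

Subtract each state row from the corresponding $r_v$. There is now one row for each arc and one for each link. The matrix is block diagonal, with one block for each loop.

Each block is a signed incidence matrix of a cycle. Its determinant has absolute value $|1\pm\prod_a\varepsilon_a|$, where the product runs over the links of the loop. This is $0$ or $2$ with equal probability, independently for different loops. Since $\|2\|=2n$,
$$\mathbb E\|\det\|=n^{\ell(\omega)}.\tag{5}$$

Suppose one row of a loop's block is replaced by a basis vector $h$. The matrix is then block triangular. If $h$ is not on that loop, the block has a zero row. If $h$ is on that loop, the remaining rows of the block describe a path, and elimination starting from $h$ shows that the block has determinant $\pm1$.

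This gives two rules for modifying the original matrix. Put $K_0=64\max(n^{-1},n^{-2})$.

**(R1)** If $t_a$ is replaced by a half $b'$ of a link $b$, then $\mathbb E\|\det\|=n^{\ell(\omega)-1}\mathbf 1_{a\sim b}$.

**(R2)** Let $y$ be a sum of one or two basis vectors. Replace by $y$ either the row $t_a$ or the state row of a node $v$. Let $T$ be the set of loops of $\omega$ through $a$, respectively $v$. Then
$$\mathbb E\|\det\|\le K_0\,n^{\ell(\omega)}\,\mathbf 1\{\text{a summand of $y$ lies on a loop in }T\}.$$

Rule (R1) is immediate. For (R2), note that $|T|\in\{1,2\}$. The blocks of the loops outside $T$ factor out and contribute $n^{\ell(\omega)-|T|}$ on average.

Expand the remaining determinant linearly in $y$. If the state row of $v$ was replaced, also expand $r_v$ as the sum of the two arc rows of $\omega$ at $v$. This gives at most four terms. Up to the order of the rows, each is obtained from the blocks of $T$ by replacing one row with a basis vector, so it lies in $\{0,\pm1,\pm2\}$. Their sum $k$ therefore satisfies $\|k\|\le64$. It is zero unless a summand of $y$ lies on $T$. This proves (R2).

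### Proof of (1)

Apply Lemma 5 with the row $t_a$ and the state row of $v$ as the two free rows. Assign measures to the other rows as follows:

- each $r_u$ has a unit point mass;
- each other link row has its law under the random sign;
- the state row of each node $u\ne v$ has the measure $\delta_{s_u^0}+w_u\delta_{s_u^1}$.

Let $\sigma_1$ be the law of $t_a$, and let $\sigma_2=\delta_{b'}$, $\sigma_3=\delta_{s_v^0}$, $\sigma_4=\delta_{s_v^1}$. Put
$$Z_i=\sum_{\omega:\,\omega_v=i}n^{\ell(\omega)}\prod_{u\ne v}w_u^{\omega_u},\qquad G_i=P_i(a\sim b).$$
By (5) and (R1),
$$Q_{13}=Z_0,\qquad Q_{14}=Z_1,\qquad Q_{23}=Z_0G_0/n,\qquad Q_{24}=Z_1G_1/n.$$

To bound $Q_{34}$, take $\omega_v=0$ and regard $s_v^1$ as replacing $t_a$. To bound $Q_{12}$, take $\omega_v=1$ and regard $b'$ as replacing the state row of $v$. Rule (R2) gives
$$Q_{34}\le K_0Z_0P_0(a\sim v),\qquad Q_{12}\le K_0Z_1P_1(b\sim v).$$
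Lemma 5, divided by $\sqrt{Z_0Z_1/n}$, now gives (1) with $K=2K_0$.

### Proof of (2)

Let $\pi_i=P(\omega_v=i)$. The absolute value of the covariance is
$$\pi_0\pi_1|G_1-G_0|=\Big(\sqrt{\pi_0\pi_1}\,\big|\sqrt{G_1}-\sqrt{G_0}\big|\Big)\Big(\sqrt{\pi_1}\sqrt{\pi_0G_0}+\sqrt{\pi_0}\sqrt{\pi_1G_1}\Big).$$
Since $\pi_iP_i\le P$, inequality (1) bounds the first factor by $K\sqrt{P(a\sim v)P(b\sim v)}$. By Cauchy–Schwarz, the second factor is at most $\sqrt{P(a\sim b)}$.

### Proof of (3)

Now take the state rows of $u$ and $v$ as the free rows, and treat all other rows as before. Choose
$$\sigma_1=\delta_{s_u^0},\qquad\sigma_2=w_u\delta_{s_u^1},\qquad\sigma_3=\delta_{s_v^0},\qquad\sigma_4=w_v\delta_{s_v^1}.$$
Let $Z$ be the partition function and let $\pi_{ij}=P(\omega_u=i,\omega_v=j)$. By (5),
$$Q_{13}Q_{24}=Z^2\pi_{00}\pi_{11},\qquad Q_{14}Q_{23}=Z^2\pi_{01}\pi_{10}.$$

To bound $Q_{12}$, take $(\omega_u,\omega_v)=(1,0)$ and regard $s_u^0$ as replacing the state row of $v$. Rule (R2) gives $Q_{12}\le K_0ZP(u\sim v)$. By symmetry the same bound holds for $Q_{34}$. Hence
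$$\big|\sqrt{\pi_{00}\pi_{11}}-\sqrt{\pi_{01}\pi_{10}}\big|\le K_0P(u\sim v).$$
The covariance equals $\pi_{00}\pi_{11}-\pi_{01}\pi_{10}$, and the two square roots sum to at most $1$. This proves (3). ∎

## 4. Proof of Theorem 3

Let $0<q\le4$ and restrict $\beta$ to a compact interval $I\subset(0,\infty)$. Unless stated otherwise, constants $c,C$ depend only on $\mathbb G,J,q,I$. Let $\rho\ge1$ bound the diameters of the edges.

For $F\subset F'$, the measure $\phi_F$ is $\phi_{F'}$ conditioned on $F'\setminus F$ being closed. Adding two paths of bounded length to $F$ and using finite energy therefore gives
$$\tau(x,y)\le C\,\tau(x',y')\qquad\text{if }|x-x'|\le2\text{ and }|y-y'|\le2.\tag{6}$$

### The loop representation

The nodes of the medial graph are the edges of $\mathbb G$. Its links are the *corners*, that is, the angles between consecutive edges at a vertex. The loops of a configuration separate primal clusters from dual clusters. Consecutive corners on a loop lie at the same vertex or at the two ends of an open edge.

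On a finite plane graph, Euler's formula gives
$$\ell(\omega)=2k(\omega)+|\omega|-\#\{\text{vertices}\}.$$
Thus $\phi_F$ is the loop measure with $n=\sqrt q$ and
$$w_e=\frac{e^{\beta J_e}-1}{\sqrt q}\quad(e\in F),\qquad w_e=0\quad(e\notin F).$$
We may work on the medial graph of any sufficiently large finite subgraph, so Theorem 4 applies to $\phi_F$.

Define
$$g(x,y)=\sup_F\ \max_{a,b}\sqrt{\phi_F(a\sim b)},\qquad g(x,e)=\sum_{u\in e}g(x,u),$$
where $a$ and $b$ range over the corners at $x$ and at $y$. The function $g$ is symmetric and periodic, with $g(x,x)=1$ and $g^2\le\tau$.

A loop through the node $e$ contains a corner at an endpoint of $e$. Hence, for every corner $a$ at $x$,
$$\sqrt{\phi_F(a\sim e)}\le C\,g(x,e).\tag{7}$$

**Lemma 6.** *If $g(x,y)\le Ae^{-\lambda|x-y|}$ for some $A,\lambda>0$ and all $x,y$, then $\xi<\infty$.*

*Proof.* Let $\Delta$ be the diameter of the cluster of $0$, viewed as a subset of the plane. A single loop traces the outer boundary of this cluster, and that boundary contains the extreme points of its convex hull. The loop therefore has corners at vertices $x,y$ with $|x|,|y|\le\Delta$ and $|x-y|\ge\Delta-2\rho$. A union bound gives
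$$\phi_F(k\le\Delta<k+1)\le CA^2(k+1)^4e^{-2\lambda(k-2\rho)}.$$
Hence $\tau(0,z)\le A'e^{-\lambda|z|}$ for some $A'$. Finite energy also gives $\tau(0,z)\le1-c$ for $z\ne0$. Together these bounds imply $\xi<\infty$. ∎

The next two lemmas show that $g$ satisfies analogues of the inequalities of Simon [22] and of Aizenman and Newman [1]. Write $\partial S$ for the set of edges with exactly one endpoint in $S$, and let $V_0=V\cap[0,1)^2$.

**Lemma 7.** *If $\xi(\beta)=\infty$, then every finite set $S\subset V$ containing $V_0$ satisfies*
$$\sum_{e\in\partial S}\sum_{u\in e}\sqrt{\tau_\beta(0,u)}\ge c.\tag{8}$$

*Proof.* Let $a,b$ be corners at $x\in S$ and $y\notin S$, and let $e\in F$. The probability $\phi_F(a\sim b)$ lies between its two conditional values given $\omega_e$. Conditioning on $\omega_e=0$ gives $\phi_{F\setminus\{e\}}$. So (1), (7) and finite energy imply
$$\sqrt{\phi_F(a\sim b)}\le\sqrt{\phi_{F\setminus\{e\}}(a\sim b)}+C\,g(x,e)g(y,e).$$
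Remove the edges of $F\cap\partial S$ one at a time. At the end, $a\sim b$ is impossible. Therefore
$$g(x,y)\le C\sum_{e\in\partial S}g(x,e)g(y,e).\tag{9}$$

For $x\in V_0$, inequality (6) gives $g(x,u)\le C\sqrt{\tau(0,u)}$. Suppose the sum in (8) is smaller than a suitable constant $c$. Then (9) and periodicity give an $R$ such that
$$g(x,y)\le\tfrac12\max_{|u-x|\le R}g(u,y)\qquad\text{whenever }|x-y|>R.$$
Iterating shows that $g$ decays exponentially. By Lemma 6, $\xi<\infty$, a contradiction. ∎

**Lemma 8.** *For $0<\lambda\le1$, put*
$$\Sigma(\beta)=\max_x\sum_yg_\beta(x,y)e^{\lambda|x-y|}\in[1,\infty].$$
*Then $1/\Sigma$ is Lipschitz on $I$, with a constant independent of $\lambda$.*

*Proof.* Define $g_N$ and $\Sigma_N$ in the same way, using only sets $F$ contained in a $\mathbb Z^2$-translate of $[-N,N]^2$. Then $g_N$ is periodic and has finite range. Each function $\beta\mapsto\phi_{F,\beta}(a\sim b)$ is either identically zero or positive and smooth. So $g_N(x,y)$ is a maximum of finitely many smooth functions of $\beta$.

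We have
$$\frac d{d\beta}\phi_{F,\beta}(a\sim b)=\sum_{e\in F}\frac{J_e}{p_e}\,\mathrm{Cov}(\mathbf 1_{a\sim b},\omega_e).$$
By (2), and by (7) for $g_N$, it follows that for almost every $\beta$,
$$\Big|\frac d{d\beta}g_N(x,y)\Big|\le C\sum_eg_N(x,e)g_N(y,e).$$
Multiply by $e^{\lambda|x-y|}$ and sum over $y$. For endpoints $u,u'$ of an edge, $|x-y|\le|x-u|+\rho+|u'-y|$. Since degrees are bounded, we obtain $|\Sigma_N'|\le C\Sigma_N^2$ almost everywhere.

Thus $1/\Sigma_N$ is $C$-Lipschitz. Finally, $\Sigma_N\uparrow\Sigma$ by monotone convergence. ∎

*Proof of Theorem 3.* Suppose $\xi(\beta)<\infty$, and put $L=\max(1,\xi(\beta))$. By (6), $g_\beta(x,y)\le Ce^{-|x-y|/(2L)}$. With $\lambda=1/(4L)$, this gives $\Sigma(\beta)\le CL^2$. Lemmas 8 and 6 then show that
$$\xi(\beta')<\infty\qquad\text{for all }\beta'\in I\text{ with }|\beta'-\beta|<c/L^2.$$
This proves both the openness and the lower bound on $\xi$ near $\beta_0$.

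Next apply (8) at $\beta_0$ to $S=\{x\in V:|x|\le r\}$, with $r\ge2$. The sum has $O(r)$ terms, so Cauchy–Schwarz gives
$$\sum_{u:\ ||u|-r|\le\rho}\tau_{\beta_0}(0,u)\ge c/r.$$
Summing over $r=3\rho,6\rho,\dots$ gives the bound $c\log R$. ∎

## 5. Proof of Theorem 1(a) and (b)

Let $1\le q\le4$. If $\xi(\beta)<\infty$, then clusters have finite mean size under $\phi^0_\beta$. Hence $\xi=\infty$ on $(\beta_c,\infty)$. By the openness in Theorem 3, $\xi(\beta_c)=\infty$. Theorem 3 with $\beta_0=\beta_c$ now gives (b) and the rate in (a).

It remains to prove divergence in every direction. Since $\phi_{F,\beta}$ is continuous and increasing in $\beta$, exchanging infima gives $\xi_z(\beta)\uparrow\xi_z(\beta_c)$ as $\beta\uparrow\beta_c$. We therefore work under $\phi^0=\phi^0_{\beta_c}$ and show that $m(z)=|z|/\xi_z(\beta_c)$ vanishes identically.

By FKG, $-\log\tau(0,z)$ is subadditive, so $m$ extends to a seminorm on $\mathbb R^2$. Suppose $m\not\equiv0$. Then there is a nonzero linear form $h$ with $|h|\le m$. By (6),
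$$\tau(x,y)\le Ce^{-|h(x)-h(y)|}.\tag{10}$$
Choose a linear form $t$ independent of $h$. Let $\kappa$ bound the variation of $t$ and $h$ along an edge. Constants may now depend on $t$ and $h$.

**Long connections.** For large $L$, apply (8) to
$$S=\{x\in V:\ |t(x)|\le L,\ |h(x)|\le4\log L\}.$$
There are $O(L)$ terms with $|h(u)|\ge4\log L-\kappa$, and by (10) they contribute $O(1/L)$ in total. There are only $O(\log L)$ other terms. Hence some vertex $u$ satisfies
$$|t(u)|\ge L-\kappa,\qquad\tau(0,u)\ge c(\log L)^{-2}.$$
Replacing $t$ by $-t$ if necessary, assume $t(u)>0$.

**Two parallel connections.** Let $W=\varepsilon\log L$, where $\varepsilon>0$ is small and fixed. Choose $z\in\mathbb Z^2$ with $t(z)=O(1)$ and $h(z)=W+O(1)$. For $s\in[L/4,L/2]$, put
$$\Gamma_s=\{x\in V:\ s\le t(x)\le s+\kappa,\ |h(x)|\le2W\}.$$
Let $A_s$ be the event that $0\not\leftrightarrow z$ and that each of $0,z$ is joined to $\Gamma_s$ by an open path whose vertices satisfy $t\le s+\kappa$.

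By FKG, the event $\{0\leftrightarrow u\}\cap\{z\leftrightarrow z+u\}$ has probability at least $c(\log L)^{-4}$. On this event, stop each of the two paths at its first vertex with $t\ge s$. By (10) and a union bound, the probability that one of these vertices is outside $\Gamma_s$, or that $0\leftrightarrow z$, is at most $Ce^{-W}=CL^{-\varepsilon}$. So for large $L$,
$$\phi^0(A_s)\ge c(\log L)^{-4}.$$

**Gluing.** By periodicity and connectedness, $\Gamma_s$ lies in a connected subgraph with at most $CW$ edges, all of whose vertices satisfy $|t-s|\le\kappa'$. Here $\kappa'\ge\kappa$ is a constant.

Let $T$ be the least level such that $0$ and $z$ are joined by an open path whose vertices satisfy $t\le T$. Take a configuration in $A_s$ and open this subgraph. Then $T\le s+\kappa'$. Also $T\ge s-\kappa'$, because every connection must use a newly opened edge. By finite energy,
$$\phi^0(|T-s|\le\kappa')\ge e^{-CW}\phi^0(A_s)\ge cL^{-C\varepsilon}(\log L)^{-4}.$$
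We can choose $cL$ values of $s$ for which the events on the left are disjoint. Thus $1\ge cL^{1-C\varepsilon}(\log L)^{-4}$. This is false when $C\varepsilon<1$ and $L$ is large. Hence $m\equiv0$. ∎

## 6. Proof of Theorem 1(c)

### Non-coexistence without ergodicity

We need a variant of the non-coexistence theorem of Sheffield [21] that also excludes coexistence with small positive probability. The proof adapts ideas from the proof of that theorem in [11].

**Lemma 9.** *Let $\psi$ be a periodic probability measure on $\{0,1\}^E$. Assume that almost surely there is at most one infinite cluster and at most one infinite dual cluster. Assume also that, conditionally on any cylinder event of positive probability, increasing local events are positively correlated. Then the event $\mathcal C$ that both infinite clusters exist has probability zero.*

*Proof.* Draw $\mathbb G^*$ periodically, so that each dual edge meets $\mathbb G$ only at one interior point of its primal edge. The open primal edges and the open dual edges form disjoint closed subsets of the plane. Connections below are by curves in these sets. Write $B(x,r)$ for a closed disc.

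Suppose $\psi(\mathcal C)>0$, and let $\varepsilon=10^{-5}$. By martingale convergence, there is a cylinder event $\mathcal K$ such that $\nu=\psi(\,\cdot\mid\mathcal K)$ satisfies $\nu(\mathcal C)\ge1-\varepsilon$.

For radii $r+1<R<R'$, let $\mathcal G_x$ be the event that $\mathcal C$ holds and that the following are true for both the primal and the dual configuration:

1. The infinite cluster meets $B(x,r)$.
2. Any two points of $B(x,r+1)$ that are joined to $\partial B(x,R)$ are joined to each other in $B(x,R)$.
3. Any two points of the infinite cluster in $B(x,R+3r)$ are joined in $B(x,R')$.

By uniqueness and periodicity, we can choose $r$, then $R$, then $R'$, so that $\psi(\mathcal C\setminus\mathcal G_x)\le\varepsilon\psi(\mathcal K)$ for every $x\in\mathbb R^2$. Then $\nu(\mathcal G_x)\ge1-2\varepsilon$ for every $x$.

Let $D=B(0,M)$ and $D'=B(0,M-R)$. Choose $M$ much larger than $R'$, and such that $\partial D$ contains no point of $\mathbb G\cap\mathbb G^*$.

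A *frame* is an ordered quadruple of points of $\partial D$ such that, for some $\vartheta$, the argument of the $j$-th point differs from $\vartheta+j\pi/2$ by less than $1/100$. Let $I_j$ be the closed arc from the $j$-th point to the next. Let $u_j$ be the unit vector with argument $\vartheta+j\pi/2+\pi/4$. Indices are taken modulo $4$. Call an event *likely* if its $\nu$-probability exceeds $1/2$.

*Claim. For every frame, a primal crossing in $D$ from $I_j$ to $I_{j+2}$ is likely for some $j\in\{1,2\}$. The same holds for dual crossings.*

Let $A_j$ be the set of $x\in D'$ such that $B(x,r)$ is joined to $I_j$ in $D$ with $\nu$-probability at least $0.9$. By positive correlation, if a union of at most four increasing local events has probability at least $1-4\varepsilon$, then one of them has probability at least $1-(4\varepsilon)^{1/4}>0.9$. By property 1, the sets $A_j$ therefore cover $D'$.

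For $x\in\partial D'$, put $x'=x+(R+2r)x/|x|$. The disc $B(x',r)$ lies outside $D$. On $\mathcal G_x\cap\mathcal G_{x'}$, properties 1 and 3 join $B(x,r)$ within $D$ to $\partial D\cap B(x,R')$. Every arc $I_j$ meeting $B(x,R')$ has $u_j\cdot x>0$. Hence
$$\text{each }x\in\partial D'\text{ lies in some }A_j\text{ with }u_j\cdot x>0.\tag{11}$$

Let $f_j(x)=\max(0,1-\operatorname{dist}(x,A_j))$, and suppose that $f_1f_3=f_2f_4=0$ on $D'$. The continuous vector field $H=\sum_jf_ju_j$ then satisfies $H\cdot u_j=1$ on $A_j$, so it never vanishes. By Brouwer's theorem, the map $x\mapsto-(M-R)H(x)/|H(x)|$ has a fixed point, which lies on $\partial D'$. At that point $H(x)$ is a negative multiple of $x$. This contradicts (11).

So there are $x\in D'$ and $j$ such that $B(x,r+1)$ is joined to each of $I_j$ and $I_{j+2}$ with probability at least $0.9$. By property 2, these arcs are joined in $D$ with probability at least $0.8-2\varepsilon$. The dual case is identical, and the claim follows.

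A primal crossing between one pair of opposite arcs excludes a dual crossing between the other pair. So the index $j$ in the claim is unique, and it is the same for primal and dual crossings. Call it the *type* of the frame.

Move one point of a frame continuously. Near a position off $\mathbb G$, the primal crossing events do not change. Near a position off $\mathbb G^*$, the dual crossing events do not change. Every position is of one of these two kinds, so the type stays constant.

The frames form a connected open subset of $(\partial D)^4$. Any two are therefore related by finitely many such moves, and so all frames have the same type. But relabelling the four points cyclically changes the type. This is a contradiction. ∎

### Uniqueness

Suppose $\phi^0_\beta\ne\phi^1_\beta$. Choose an edge $e$ and a number $\bar p$ such that
$$\phi^0_\beta(\omega_e)<\bar p<\phi^1_\beta(\omega_e).\tag{12}$$

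**Step 1: a limit of torus measures.** On $\mathbb G/(N\mathbb Z)^2$, let $\psi_{N,\beta}$ be the FK measure. Let $P_{N,\beta}$ be the loop measure on its medial graph, with $n=\sqrt q$ and $w_f=(e^{\beta J_f}-1)/\sqrt q$ for each edge $f$.

On the torus, Euler's formula reads
$$\ell(\omega)=2k(\omega)+|\omega|-\#\{\text{vertices}\}-2\gamma(\omega),$$
where $\gamma(\omega)\in\{0,1\}$ is the total genus of a thin neighbourhood of the open subgraph. Hence $q^{-1}\psi_{N,\beta}\le P_{N,\beta}\le q\,\psi_{N,\beta}$.

Under $P_{N,\beta}$, the odds that $e$ is open lie between $w_e/n$ and $nw_e$. By continuity, we can therefore choose $\beta_N$ in a fixed compact subset of $(0,\infty)$ with $P_{N,\beta_N}(\omega_e)=\bar p$. Pass to a subsequence along which
$$\beta_N\to\beta',\qquad P_{N,\beta_N}\to\mu,\qquad\psi_{N,\beta_N}\to\psi,$$
where the measures converge on local events. The limits are periodic and mutually absolutely continuous, and $\mu(\omega_e)=\bar p$.

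The measure $\psi$ inherits uniform finite energy and the conditional FKG inequality. By the Burton–Keane theorem and Lemma 9, $\psi(\mathcal C)=0$. Hence $\mu(\mathcal C)=0$. An infinite interface borders both an infinite cluster and an infinite dual cluster. So all interfaces are finite loops, $\mu$-almost surely.

**Step 2: the limit is a mixture.** Let $\mathcal N$ be the tail event that there is no infinite primal cluster. For finite $\Lambda\subset V$, let $U$ be the set of vertices whose cluster is contained in $\Lambda$. Let $E(U)$ be the set of edges with both endpoints in $U$.

The event $\{U=U_0\}$ is local and does not depend on the edges of $E(U_0)$. On this event, all edges of $\partial U_0$ are closed, so the loop weight factorises. Given $U$ and the configuration off $E(U)$, the law on $E(U)$ under $P_{N,\beta_N}$ is therefore $\phi_{E(U),\beta_N}$, for large $N$. This property passes to $\mu$, with parameter $\beta'$.

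On $\mathcal N$, we have $E(U)\uparrow E$ as $\Lambda\uparrow V$. Thus $\mu(A\cap\mathcal N)=\phi^0_{\beta'}(A)\,\mu(\mathcal N)$ for every local event $A$.

On $\mathcal N^c$, there is almost surely no infinite dual cluster. The dual configuration is governed by the same loop measure, with weights $1/w_f$. The same argument on $\mathbb G^*$ gives $\mu(A\cap\mathcal N^c)=\phi^1_{\beta'}(A)\,\mu(\mathcal N^c)$. With $\alpha=\mu(\mathcal N)$, we obtain
$$\mu=\alpha\,\phi^0_{\beta'}+(1-\alpha)\,\phi^1_{\beta'}.\tag{13}$$

**Step 3: the mixture is trivial.** Apply (3) to $P_{N,\beta_N}$ and let $N\to\infty$. For each $r$ and all sufficiently large $z\in\mathbb Z^2$,
$$|\mathrm{Cov}_\mu(\omega_e,\omega_{e+z})|\le K\,\mu(\text{an interface through $e$ reaches distance $r$ from $e$}).$$
By Step 1, the right-hand side tends to $0$ as $r\to\infty$. By (13) and mixing, as $|z|\to\infty$ the covariance tends to
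$$\alpha(1-\alpha)\big(\phi^1_{\beta'}(\omega_e)-\phi^0_{\beta'}(\omega_e)\big)^2.$$
This quantity must therefore vanish. So $\bar p=\mu(\omega_e)$ equals $\phi^0_{\beta'}(\omega_e)$ or $\phi^1_{\beta'}(\omega_e)$.

If $\beta'=\beta$, this contradicts (12). If $\beta'<\beta$, both values are at most $\phi^0_\beta(\omega_e)$. If $\beta'>\beta$, both are at least $\phi^1_\beta(\omega_e)$. These cases also contradict (12). Hence $\phi^0_\beta=\phi^1_\beta$. ∎
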